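# Souslin's hypothesis can hold at the least inaccessible cardinal

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show, relative to a $(\kappa+3)$-strong cardinal, that it is consistent that the least inaccessible cardinal carries no Souslin tree. Thus an inaccessible cardinal without Souslin trees need not be weakly compact. In fact there can be a proper class of inaccessible cardinals, none of which carries a Souslin tree. We also show that if $2^\kappa>\kappa^+$, then no Radin extension in which $\kappa$ stays regular contains a $\kappa$-Souslin tree.

## 1. Introduction

For regular uncountable $\kappa$, a *$\kappa$-Souslin tree* is a tree of height $\kappa$ with no chain or antichain of size $\kappa$. Weakly compact cardinals carry no Souslin trees. Jensen [13] proved that in $L$ every other regular uncountable cardinal carries one. This leaves the following problem, where "inaccessible" means strongly inaccessible.

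> Is it consistent that an inaccessible cardinal $\kappa$ is not weakly compact and there is no $\kappa$-Souslin tree? Can $\kappa$ be the least inaccessible?

The first question is Question 6.1(2) of Ben-Neria and Zhang [2], and it is listed as open by Benhamou and Zhang [4]. Both questions appear in [14].

**Previous results.** The analogous consistency statement is known for weakly inaccessible cardinals that are not strong limits; see [4]. At inaccessible cardinals, the closest results concern the principles used to build Souslin trees.

- Diamond on a nonreflecting stationary set yields a Souslin tree. Brodsky and Rinot [5] gave sufficient conditions that do not assume diamond.
- Woodin used Radin forcing to make $\diamondsuit_\kappa$ fail at an inaccessible $\kappa$. Ben-Neria [1] combined this with strong stationary reflection, and Ben-Neria and Zhang [2, 3] strengthened these results.
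- Golshani [11] made weak diamond fail at the least inaccessible, starting from a $(\kappa+3)$-strong cardinal.

To my knowledge, Souslin trees had not been excluded at any inaccessible that is not weakly compact. We answer both questions positively.

**Theorem A.** *Assume GCH, and let $\kappa$ be $(\kappa+3)$-strong. There is a forcing extension in which $\kappa$ is Mahlo and every weakly inaccessible $\delta\le\kappa$ is inaccessible and carries no $\delta$-Souslin tree.*

In this extension neither the least inaccessible nor the least Mahlo cardinal carries a Souslin tree. Cutting the extension at $\kappa$ gives a model of ZFC with a proper class of inaccessibles, none of which carries a Souslin tree.

**Theorem B.** *Suppose $2^\kappa>\kappa^+$, and $G$ is generic for Radin forcing with a measure sequence on $\kappa$ of positive length. If $\kappa$ is regular in $V[G]$, then $V[G]$ has no $\kappa$-Souslin tree.*

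In particular, Woodin's model and Ben-Neria's model for the failure of $\diamondsuit_\kappa$ have no $\kappa$-Souslin trees.

**Method.** We use two ideas from [1]. The first is Woodin's counting argument: a guess made at a point of the Radin club has few possible values in the ground model. The second is Ben-Neria's theorem that a set belonging to cofinally many of the measures stays stationary.

The new step is to extract from a Souslin tree a principle to which these ideas apply. Its guesses are correct only cofinally often below $\nu$, but this happens for club many $\nu$. We then use the counting argument twice, first at $\nu$ and then at $\kappa$.

For Theorem A we interleave collapses using guiding generics, following Foreman–Woodin [8] and Cummings [6], as Golshani [11] does. We prove the properties of this forcing that we need.

**Conventions.** We write $q\le p$ when $q$ is stronger than $p$. A poset is $\theta$-closed if descending sequences of length less than $\theta$ have lower bounds. In Sections 3–5, ranks $V_\alpha$ and cardinal arithmetic are those of the ground model unless stated otherwise.

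## 2. What a Souslin tree guesses

**Lemma 1.** *Suppose $\kappa$ is inaccessible and there is a $\kappa$-Souslin tree. Then there are functions $f_\nu$ $(\nu<\kappa)$, with $f_\nu(\eta)\subseteq\eta$ for $\eta<\nu$, with the following property. For every $X\subseteq\kappa$ and every unbounded $E\subseteq\kappa$, there are club many $\nu<\kappa$ such that*
$$\{\eta\in E\cap\nu: f_\nu(\eta)=X\cap\eta\}\text{ is unbounded in }\nu.$$

*Proof.* Let $T$ be $\kappa$-Souslin. After discarding the nodes with fewer than $\kappa$ extensions, every node has extensions on all higher levels. Since there is no cofinal branch, every node has two incomparable extensions.

Above any node $t$ there is an antichain of any given size $\mu<\kappa$. To see this, choose increasing levels $\langle\delta_i:i\le\mu\rangle$, starting at the level of $t$, such that every node on level $\delta_i$ has two extensions on level $\delta_{i+1}$. Choose $t'$ above $t$ on level $\delta_\mu$. For each $i<\mu$, take an extension of $t'\restriction\delta_i$ on level $\delta_{i+1}$ different from $t'\restriction\delta_{i+1}$. These nodes form an antichain.

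Since $\kappa$ is inaccessible, we can therefore fix, for each $\eta<\kappa$ and $t\in T_\eta$, pairwise incomparable nodes $\langle t^y:y\subseteq\eta\rangle$ strictly above $t$. Choose $t_\nu\in T_\nu$ for each $\nu$. Let $f_\nu(\eta)$ be the unique $y$ such that $t_\nu$ extends $(t_\nu\restriction\eta)^y$, or $\emptyset$ if there is none.

Fix $X$ and $E$. For $\xi<\kappa$, let $D_\xi$ be the set of nodes extending $t^{X\cap\eta}$ for some $\eta\in E\setminus\xi$ and $t\in T_\eta$. This set is dense and open in $T$. It contains a maximal antichain, which has size less than $\kappa$. So $D_\xi$ contains all nodes from some level $h(\xi)<\kappa$ on.

If $\nu$ is closed under $h$, then $t_\nu\in D_\xi$ for every $\xi<\nu$. Thus for every $\xi<\nu$ there is $\eta\in E\cap[\xi,\nu)$ with $f_\nu(\eta)=X\cap\eta$. ∎

## 3. Radin forcing, with or without collapses

Put $\nu^*=|V_{\nu+\omega}|^+$. We treat two cases together. For inaccessible $\mu>\nu$, let

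- $Q(\nu,\mu)=\{\emptyset\}$ in the *plain case*;
- $Q(\nu,\mu)=\mathrm{Col}(\nu^*,{<}\mu)$ in the *collapsing case*.

In both cases $Q(\nu,\mu)$ is $\nu^*$-closed and $\mu$-cc. Also $Q(\nu,\mu)=Q(\nu,\mu')\cap V_\mu$ for inaccessible $\mu'\ge\mu$.

### Points

A *guide* on an inaccessible $\mu$ is a set $F\subseteq\prod_{\nu<\mu}Q(\nu,\mu)$ satisfying the following.

- **(G1)** Given $H_i\in F$ for $i<\mu$, there is $H\in F$ such that, for each $i$, $H(\nu)\le H_i(\nu)$ on a club.
- **(G2)** Given dense open sets $D_\nu\subseteq Q(\nu,\mu)$ for $\nu<\mu$, there is $H\in F$ with $H(\nu)\in D_\nu$ on a club.

In the plain case there is exactly one guide on $\mu$.

We define *points* $u=(\kappa_u,F_u,\langle u(\alpha):\alpha<\ell_u\rangle)$ by recursion on $\kappa_u$. Write $V_u$ for $V_{\kappa_u}$, and $v\prec u$ when $v$ is a point in $V_u$. We require that $\kappa_u$ is inaccessible, that $F_u$ is a guide on $\kappa_u$, and that each $u(\alpha)$ is an ultrafilter on $V_u$ containing $\{v:v\prec u\}$.

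Call $A\subseteq V_u$ *$u$-large* if it belongs to every $u(\alpha)$, and *$u$-null* if it belongs to none. We further require, for each $\alpha<\ell_u$:

- **(P1)** For each $z\in V_u$, $\{v:z\in V_v\}\in u(\alpha)$. If $A_z\in u(\alpha)$ for all $z\in V_u$, then $\{v:\forall z\in V_v\ (v\in A_z)\}\in u(\alpha)$.
- **(P2)** For $A\subseteq V_u$, we have $\{v:A\cap V_v\text{ is }v\text{-large}\}\in u(\alpha)$ if and only if $A\in u(\beta)$ for all $\beta<\alpha$.
- **(P3)** For $H\subseteq V_u$, we have $\{v:H\cap V_v\in F_v\}\in u(\alpha)$ if and only if $H\in F_u$.

In the collapsing case only, we also require:

- **(P4)** $\ell_u\le 2^{\kappa_u}$ and $2^{\kappa_u}>\kappa_u^+$.

Taking complements in (P2), the set $\{v:A\cap V_v\text{ is not }v\text{-null}\}$ belongs to $u(\alpha)$ if and only if $A\in u(\beta)$ for some $\beta<\alpha$.

Let $u\restriction\alpha=(\kappa_u,F_u,\langle u(\beta):\beta<\alpha\rangle)$. Properties (P1)–(P3) are immediate when
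$$u(\alpha)=\{A\subseteq V_u:u\restriction\alpha\in j(A)\}$$
for an elementary embedding $j$ with critical point $\kappa_u$. So the measure sequences used in Radin forcing [1, 10, 16] are, up to coding, points in the plain case.

By (P1), each $u(\alpha)$ is normal and $\kappa_u$-complete, and it contains $\{v:\kappa_v\in E\}$ for every club $E\subseteq\kappa_u$. We record two further consequences.

- **(N1)** Given sets $X_v\subseteq V_v$, there is $X\subseteq V_u$ with $X_v=X\cap V_v$ for $u(\alpha)$-almost all $v$.
- **(N2)** If $|S(v)|\le\kappa_v$ for all $v\prec u$, then the set
$$[S]_{u,\alpha}=\{X\subseteq\kappa_u:\{v:X\cap\kappa_v\in S(v)\}\in u(\alpha)\}$$
has size at most $\kappa_u$.

For (N1), take $X=\{z:\{v:z\in X_v\}\in u(\alpha)\}$. For (N2), index each $S(v)$ by ordinals below $\kappa_v$. If $X\in[S]_{u,\alpha}$, then by normality the index of $X\cap\kappa_v$ is constant on a set in $u(\alpha)$. This constant determines $X$.

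### Promises

A *$u$-promise* is a function $a$ whose domain is a $u$-large set of points and which has the form $a(v)=H(\kappa_v)$ for some $H\in F_u$. If $\ell_u=0$, we allow only the empty promise.

Write $b\le a$ if $\operatorname{dom}b\subseteq\operatorname{dom}a$ and $b(v)\le a(v)$ on $\operatorname{dom}b$. Let $a|v$ be $a\restriction V_v$ if $\ell_v>0$, and $\emptyset$ otherwise.

**Lemma 2.** *Let $\ell_u>0$.*

1. *If $a$ is a $u$-promise, then $a|v$ is a $v$-promise for a $u$-large set of $v$.*
2. *Any $u$-promises $a_z$ $(z\in V_u)$ have a diagonal bound. This is a $u$-promise $a$ such that $v\in\operatorname{dom}a_z$ and $a(v)\le a_z(v)$ whenever $v\in\operatorname{dom}a$ and $z\in V_v$. In particular, fewer than $\kappa_u$ promises have a common lower bound.*
3. *Given dense open sets $D_v\subseteq Q(\kappa_v,\kappa_u)$ for $v\prec u$, there is a $u$-promise $a$ with $a(v)\in D_v$ on its domain.*

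*Proof.* Part 1 follows from (P2) and (P3), and part 2 from (G1) and (P1). Part 3 is trivial in the plain case. In the collapsing case, (P4) implies that fewer than $\nu^*$ points have $\kappa_v=\nu$. Intersect their dense sets and apply (G2). ∎

### The forcing

Let $w$ be a point. A condition in $\mathbb P(w)$ is a finite sequence of *blocks* $\langle(c_i,u_i,a_i):i\le n\rangle$ such that:

- $u_0\prec\dots\prec u_n=w$;
- $c_i\in Q(\kappa_{u_{i-1}},\kappa_{u_i})$, where $\kappa_{u_{-1}}=0$;
- $a_i$ is a $u_i$-promise, and for each $v\in\operatorname{dom}a_i$ we have $c_i\in V_v$ and, if $i>0$, $u_{i-1}\prec v$.

Let $q\le p$ if every point of $p$ occurs in $q$ and every block $(d,v,b)$ of $q$ satisfies the following. Let $(c,u,a)$ be the first block of $p$ with $\kappa_v\le\kappa_u$; we say that $(d,v,b)$ lies in this block. Then:

- $v=u$ or $v\in\operatorname{dom}a$;
- $b\le a$;
- if $(d,v,b)$ is the first block of $q$ lying in $(c,u,a)$, then $d\le c$; otherwise $d\le a(v^-)$, where $v^-$ is the point preceding $v$ in $q$.

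This relation is transitive. In the plain case $\mathbb P(w)$ is Radin forcing, and it differs from the usual presentations only in bookkeeping conventions.

A *stem* is a pair $s=(p,c)$ with $p\in\mathbb P(u)$ and $c\in Q(\kappa_u,\kappa_w)$ for some $u\prec w$, or with $p=\emptyset$ and $c\in Q(0,\kappa_w)$. All stems belong to $V_w$. For stems, $(p',c')\le(p,c)$ means that $c'\le c$ and either $p'=p=\emptyset$, or $p'\le p$ in the same poset $\mathbb P(u)$.

For a stem $s=(p,c)$ and a $w$-promise $a$, write
$$[s,w,a]=[p,c,w,a]=p^\frown\big(c,\,w,\,a\restriction\{v:s\in V_v\}\big).$$
Every condition has this form. The following facts are immediate from the definitions and Lemma 2.

- **Chain condition.** Conditions with the same stem are compatible. So $\mathbb P(w)$ is $\kappa_w^+$-cc. Its size is at most $2^{\kappa_w}$.
- **Insertion.** If $\ell_w>0$, then for a $w$-large set of $v$ we have
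$$\big[[s,v,a|v],\,a(v),\,w,\,a\big]\le[s,w,a].$$
Points can be inserted in the same way into any block whose point has positive length.
- **Factorization.** The conditions in which a given $u\prec w$ occurs form an open set. This set is the product of $\mathbb P(u)$ with the poset of parts above $u$. Below a condition with a block $(c_i,u_i,\emptyset)$ where $\ell_{u_i}=0$, the poset $Q(\kappa_{u_{i-1}},\kappa_{u_i})$ below $c_i$ is a factor.

Let $G$ be $\mathbb P(w)$-generic. Let $\Gamma$ be the set of points other than $w$ that occur in $G$, and let $C=\{\kappa_v:v\in\Gamma\}$. For $u\in\Gamma$, factorization gives a $\mathbb P(u)$-generic filter $G_u$, whose corresponding set of points is $\Gamma\cap V_u$.

**Lemma 3.** *Let $u\in\Gamma\cup\{w\}$. If $\ell_u=0$, then $C\cap\kappa_u$ is empty or has a maximum. If $\ell_u>0$, then $C\cap\kappa_u$ is club in $\kappa_u$, and a ground model set $A\subseteq V_u$ is $u$-null if and only if $\{\kappa_v:v\in A\cap\Gamma\}$ is bounded in $\kappa_u$.*

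*Proof.* Nothing can be inserted into a block with empty promise, which gives the first assertion.

Suppose $\ell_u>0$. We can remove any null set from the domain of the promise at $u$, and we can insert arbitrarily high points from any non-null set. By density, this gives the last assertion and the unboundedness of $C\cap\kappa_u$.

For closure, suppose $\kappa_{u_{i-1}}<\delta<\kappa_{u_i}$ in some condition. Restricting $a_i$ to points above $\delta$ forces that $\delta$ is not a limit point of $C$. ∎

## 4. Analysis of the forcing

Fix a point $w$ and put $\kappa=\kappa_w$. Stems, promises and null sets refer to $w$ unless stated otherwise. Lemmas 4–7 adapt the standard analysis of Radin forcing [10].

Suppose $\ell_w>0$. Call a set $\Sigma$ of stems *open* if it is closed under strengthening. For open $\Sigma$, a stem $s$ and a promise $a$, put
$$B(\Sigma,s,a)=\{v\in\operatorname{dom}a:\ s\in V_v\text{ and }([s,v,b],a(v))\in\Sigma\text{ for some }v\text{-promise }b\}.$$
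Let $\Sigma'$ be the set of $s$ such that $B(\Sigma,s,a)$ is non-null for some $a$.

The set $\Sigma'$ is open, and $(\Sigma\cup\Pi)'=\Sigma'\cup\Pi'$ for open $\Sigma,\Pi$. If $a$ witnesses $s\in\Sigma'$, then so does any promise that is below $a$ on a large set.

For open $D\subseteq\mathbb P(w)$, let $\Sigma_0(D)$ be the set of stems of members of $D$, and let $\Sigma_{n+1}(D)=\Sigma_n(D)'$.

**Lemma 4.** *If $\ell_w>0$ and $D$ is dense open, then every stem has a strengthening in $\bigcup_n\Sigma_n(D)$.*

*Proof.* We first find, for each open $\Sigma$, a promise $a_\Sigma$ with the following property.

$(*)$ If $v\in\operatorname{dom}a_\Sigma$, $q\in\mathbb P(v)$, $d\le a_\Sigma(v)$ and $(q,d)\in\Sigma$, then the stem of $q$ belongs to $\Sigma'$.

For $v\prec w$, let $D_v$ be the set of $d\in Q(\kappa_v,\kappa)$ such that, for every $q\in\mathbb P(v)$, either $(q,d)\in\Sigma$ or no $d'\le d$ has $(q,d')\in\Sigma$. This set is dense open because $|\mathbb P(v)|<\kappa_v^*$. Take a promise $a$ with $a(v)\in D_v$ on its domain.

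Obtain $a_\Sigma$ by removing from $\operatorname{dom}a$ all null sets of the form $B(\Sigma,s,a)$. Their union is null by (P1), since $v\in B(\Sigma,s,a)$ implies $s\in V_v$. In the situation of $(*)$ we have $(q,a(v))\in\Sigma$. So $v\in B(\Sigma,s,a)$, where $s$ is the stem of $q$. As $v$ was not removed, this set is non-null. This proves $(*)$.

Now let $a$ be below every $a_{\Sigma_n(D)}$. Given a stem $s$, take $r\le[s,w,a]$ in $D$. Let $v_1\prec\dots\prec v_n$ be the points of $r$ that lie above the points of $s$ and below $w$. Cutting $r$ just before $v_1,\dots,v_n,w$ gives stems $s_0,\dots,s_n$, with $s_0\le s$ and $s_n\in\Sigma_0(D)$.

For $k\ge1$ we have $s_k=(q_k,d_k)$, where $d_k\le a(v_k)$ and $q_k\in\mathbb P(v_k)$ has stem $s_{k-1}$. Applying $(*)$ $n$ times gives $s_0\in\Sigma_n(D)$. ∎

**Lemma 5.** *For every stem $s$ and sentence $\sigma$ of the forcing language, there are $s'\le s$ and a promise $a$ such that $[s',w,a]$ decides $\sigma$.*

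*Proof.* If $\ell_w=0$, every extension of $[s,w,\emptyset]$ has this form. So assume $\ell_w>0$.

Let $\Sigma$ be the set of stems of conditions forcing $\sigma$. We show that $\Sigma'\subseteq\Sigma$. The same then holds for $\neg\sigma$. Hence $\Sigma_n(D)\subseteq\Sigma_0(D)$ for all $n$, where $D$ is the set of conditions deciding $\sigma$, and Lemma 4 finishes the proof.

Let $s\in\Sigma'$, witnessed by $a$. By Lemma 2(2), we may assume that $[t,w,a]\Vdash\sigma$ for every $t\in\Sigma$. Fix $\alpha$ with $B=B(\Sigma,s,a)\in w(\alpha)$. For $v\in B$ choose a witnessing $v$-promise $b_v$, given by $H_v\in F_v$.

By (N1), we may shrink $B$ within $w(\alpha)$ so that, for fixed $A$ and $H$,
$$\operatorname{dom}b_v=A\cap V_v\quad\text{and}\quad H_v=H\cap V_v\qquad(v\in B).$$
By (P3), $H\in F_w$. By (P2), $A\in w(\beta)$ for all $\beta<\alpha$. Put
$$A^-=\{x\in A:A\cap V_x\text{ is }x\text{-large}\},\qquad B^+=\{x\prec w:B\cap V_x\text{ is not }x\text{-null}\}.$$
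By (P2), $A^-\in w(\beta)$ for $\beta<\alpha$, and $B^+\in w(\beta)$ for $\alpha<\beta<\ell_w$. So there is a promise $a^*\le a$ whose domain is contained in $A^-\cup B\cup B^+$ and which satisfies $a^*(x)\le H(\kappa_x)$. We claim that $[s,w,a^*]\Vdash\sigma$.

Let $r\le[s,w,a^*]$. Let $x$ be the first point of $r$ above $s$ that is not in $A^-$; possibly $x=w$. If $x\in B$, put $v=x$. Otherwise $B\cap V_x$ is not $x$-null, and we insert some $v\in B$ into the block of $x$.

In either case, all points strictly between $s$ and $v$ lie in $A^-$. We may therefore restrict to $A$ the promises at those points and at $v$. The resulting extension of $r$ is below
$$\big[[s,v,b_v],\,a(v),\,w,\,a\big],$$
which forces $\sigma$. This proves the claim, so $s\in\Sigma$. ∎

Let $u\prec w$, and let $\Phi$ be a set of sentences. Say that $(c,a)$ *reduces $\Phi$ to $u$* if, for each $\sigma\in\Phi$, the condition $[p,c,w,a]$ decides $\sigma$ for densely many $p\in\mathbb P(u)$. This property persists when $c$ and $a$ are strengthened.

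**Lemma 6.** *If $|\Phi|<\kappa_u^*$, then for a dense open set of $c\in Q(\kappa_u,\kappa)$ there is $a$ such that $(c,a)$ reduces $\Phi$ to $u$.*

*Proof.* There are fewer than $\kappa_u^*$ pairs $(p,\sigma)\in\mathbb P(u)\times\Phi$. Treat them in turn by Lemma 5, building a descending sequence in the $\kappa_u^*$-closed poset $Q(\kappa_u,\kappa)$. Take a lower bound of this sequence and a lower bound of the promises used. ∎

**Lemma 7.** *If $u\in\Gamma$, then every subset of $V_u$ in $V[G]$ belongs to $V[G_u]$.*

*Proof.* Use induction on $\kappa_w$. Let $\dot X$ name the subset. By Lemma 6 and density, $G$ contains a condition $[p,c,w,a]$, with $p\in\mathbb P(u')$ and $u$ occurring in $p$, such that $(c,a)$ reduces the sentences "$z\in\dot X$" $(z\in V_u)$ to $u'$. Then $\dot X^G\in V[G_{u'}]$. If $u'\ne u$, apply the induction hypothesis to $u'$. ∎

The next lemma is the form of Woodin's argument that we need.

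**Lemma 8 (Covering).** *Suppose $\ell_w>0$. Let $g\in V[G]$ be a function on $\Gamma$ such that each $g(v)$ belongs to the ground model's $V_{\kappa_v+2}$. Then there is a function $S\in V$, with $|S(v)|\le\kappa_v$ for all $v\prec w$, such that $g(v)\in S(v)$ for all sufficiently high $v\in\Gamma$.*

*Proof.* Choose a name $\dot g$ for $g$ that is forced to be a function. For $v\prec w$, let $\Phi_v$ consist of the sentences "$(v,y)\in\dot g$" for $y\in V_{\kappa_v+2}$.

By Lemmas 6 and 2(3), there are a promise $a$ and promises $a_v$, for $v\in\operatorname{dom}a$, such that $(a(v),a_v)$ reduces $\Phi_v$ to $v$. Put
$$S(v)=\{y\in V_{\kappa_v+2}:\ \exists p\in\mathbb P(v)\ \ [p,a(v),w,a_v]\Vdash(v,y)\in\dot g\},$$
and put $S(v)=\emptyset$ outside $\operatorname{dom}a$. Different values $y$ have incompatible witnesses $p$. So $|S(v)|\le\kappa_v$ by the chain condition of $\mathbb P(v)$.

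Let $a^*\le a$ be a diagonal bound of the $a_v$. By density, $G$ contains some $[s,w,a']$ with $a'\le a^*$. Let $v\in\Gamma$ lie above $s$, and put $y=g(v)$. Take $r\in G$ below $[s,w,a']$ that contains $v$ and forces $(v,y)\in\dot g$.

Write $r=p^\frown r^+$ with $p\in\mathbb P(v)$. Then $r\le[p,a(v),w,a_v]$. Choose $p'\le p$ such that $[p',a(v),w,a_v]$ decides "$(v,y)\in\dot g$". This condition and $r$ have the common extension $p'^\frown r^+$, so the decision is positive. Thus $y\in S(v)$. ∎

For the rest of this section assume $\ell_w>0$. For non-null $A$, let $o(A)$ be the least $\alpha$ with $A\in w(\alpha)$. Put
$$\rho=\sup\{o(A)+1:A\text{ is non-null}\}\le\ell_w.$$
The next lemma extends Mitchell's regularity theorem [15] and Ben-Neria's stationarity theorem [1, §2] to our forcing.

**Lemma 9.**

1. *If $\operatorname{cf}\ell_w>\kappa$, or if $\kappa$ is regular in $V[G]$, then $\operatorname{cf}\rho>\kappa$ in $V$.*
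2. *Suppose $\operatorname{cf}\rho>\kappa$. Then $\kappa$ is inaccessible in $V[G]$. If $Y\in w(\alpha)$ for unboundedly many $\alpha<\rho$, then $\{\kappa_v:v\in\Gamma\cap Y\}$ is stationary in $V[G]$.*

*Proof.* (1) Given non-null sets $A_z$ for $z\in V_\kappa$, let
$$Z=\{v:A_z\cap V_v\text{ is not }v\text{-null, for every }z\in V_v\}.$$
By (P1) and (P2),
$$Z\in w(\alpha)\iff\alpha>o(A_z)\text{ for all }z.\tag{$\dagger$}$$
It suffices to show that $Z$ is always non-null, since then $o(Z)<\rho$ is a strict bound for the $o(A_z)$.

If $\operatorname{cf}\ell_w>\kappa$, this follows from $(\dagger)$. Suppose instead that $\kappa$ is regular in $V[G]$. Then there are unboundedly many $v\in\Gamma$ such that $A_z\cap\Gamma$ is unbounded below $\kappa_v$ for every $z\in V_v$. By Lemma 3, these points belong to $Z$, and so $Z$ is non-null.

(2) Fix $Y$ as stated, a name $\dot h$ for a function from $\kappa$ to $\kappa$, a condition $[s_0,w,a_0]$, and $\xi<\kappa$. We find an extension that contains a point $v\in Y$ with $\kappa_v>\xi$ and forces $\kappa_v$ to be closed under $\dot h$.

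This suffices. Taking $Y$ to be the set of all points shows that $\kappa$ stays regular, and the general case gives stationarity. Also, $\kappa$ stays a strong limit by Lemma 7, since each $\mathbb P(u)$ with $u\prec w$ has size less than $\kappa$.

For $i<\kappa$, let $D_i$ be the dense open set of conditions that contain some point $u\ne w$ and force $i,\dot h(i)<\kappa_u$. Write $\Sigma^i_n=\Sigma_n(D_i)$. Taking a diagonal bound of witnesses, we obtain $a\le a_0$ such that:

- (a) if $t\in\Sigma^i_0$, then $[t,w,a]\in D_i$;
- (b) if $t\in\Sigma^i_{n+1}$, then $B(\Sigma^i_n,t,a)$ is non-null.

For (a), note that $t\in\Sigma^i_0\cap V_x$ implies $(i,t)\in V_x$.

By Lemma 4, choose for every stem $s$ and every $i<\kappa$ a stem $s^i\le s$ in $\bigcup_n\Sigma^i_n$.

There are at most $\kappa$ sets in (b). Pick $\alpha<\rho$ above all their $o$-values, with $Y\in w(\alpha)$. By (P1) and $(\dagger)$, there is $v\in Y$ with $\kappa_v>\xi$ that can be inserted into $[s_0,w,a]$ and satisfies, for all $i<\kappa_v$, $n<\omega$ and stems $s\in V_v$:

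- $s^i\in V_v$;
- if $s\in\Sigma^i_{n+1}$, then $B(\Sigma^i_n,s,a)\cap V_v$ is not $v$-null.

Let $r_0$ be the result of inserting $v$. Given $r\le r_0$ and $i<\kappa_v$, we find an extension of $r$ forcing $\dot h(i)<\kappa_v$.

Write $r=[s,v,b]^\frown r^+$, and note that $b\le a$. Strengthen $s$ to $t=s^i$, say $t\in\Sigma^i_n$. If $n>0$, insert a point $x\in B(\Sigma^i_{n-1},t,a)$ into the block of $v$, and strengthen the promise at $x$ below one witnessing this membership. Since $b(x)\le a(x)$, the stem preceding $v$ now belongs to $\Sigma^i_{n-1}$.

After $n$ such steps we reach $r'=[t',v,b]^\frown r^+\le r$ with $t'\in\Sigma^i_0$. Then $r'\le[t',w,a]\in D_i$. All points of $t'$ lie below $v$, so $r'\Vdash\dot h(i)<\kappa_v$. ∎

## 5. There are no Souslin trees

The plain case of the following theorem is Theorem B.

**Theorem 10.** *In either case, let $w$ be a point with $\ell_w>0$, let $\kappa=\kappa_w$, and suppose $2^\kappa>\kappa^+$. If $G$ is $\mathbb P(w)$-generic and $\kappa$ is regular in $V[G]$, then in $V[G]$ the cardinal $\kappa$ is inaccessible and there is no $\kappa$-Souslin tree.*

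*Proof.* By Lemma 9, $\operatorname{cf}\rho>\kappa$ and $\kappa$ is inaccessible in $V[G]$. Suppose $V[G]$ has a $\kappa$-Souslin tree, and let $\langle f_\nu:\nu<\kappa\rangle$ be given by Lemma 1. Put
$$E=\{\kappa_x:x\in\Gamma,\ \ell_x=0\}.$$
By Lemma 3, $E$ is the set of non-limit points of $C$, so it is unbounded in $\kappa$.

**Step 1: covering at each limit point.** Let $v\in\Gamma$ with $\ell_v>0$. Consider the function on $\Gamma\cap V_v$ that sends $x$ to $f_{\kappa_v}(\kappa_x)$ if this set is in $V$, and to $\emptyset$ otherwise. This function is a subset of $V_v$, so it lies in $V[G_v]$ by Lemma 7.

Apply Lemma 8 to $\mathbb P(v)$ to obtain a covering function $S_v\in V$ for it. Define
$$g(v)=[S_v]_{v,0},$$
computed in $V$. By (N2), $g(v)$ is a ground model family of at most $\kappa_v$ subsets of $\kappa_v$. For $\ell_v=0$, put $g(v)=\emptyset$. This defines a function $g\in V[G]$.

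We claim that
$$\text{for every }X\in\mathcal P(\kappa)^V,\quad X\cap\kappa_v\in g(v)\text{ for club many }\kappa_v\in C.\tag{1}$$
By Lemma 1, there are club many limit points $\kappa_v$ of $C$ such that $f_{\kappa_v}(\eta)=X\cap\eta$ for unboundedly many $\eta\in E\cap\kappa_v$. For such $v$, the ground model set
$$A=\{x\prec v:\ell_x=0\text{ and }X\cap\kappa_x\in S_v(x)\}$$
meets $\Gamma$ unboundedly below $\kappa_v$. So $A$ is not $v$-null, by Lemma 3.

By (P2) applied to the empty set, only the measure $v(0)$ concentrates on points of length $0$. Hence $A\in v(0)$, which says that $X\cap\kappa_v\in g(v)$. This proves (1).

**Step 2: covering at $\kappa$.** Apply Lemma 8 to $g$ to obtain a covering function $R\in V$. In $V$, let $S(v)$ be the union of those members of $R(v)$ that have size at most $\kappa_v$. Then $|S(v)|\le\kappa_v$, and $g(v)\subseteq S(v)$ for all sufficiently high $v\in\Gamma$.

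For $X\in\mathcal P(\kappa)^V$, the set $Y_X=\{v:X\cap\kappa_v\notin S(v)\}$ lies in $V$. By (1), $\{\kappa_v:v\in\Gamma\cap Y_X\}$ is nonstationary. So Lemma 9(2) gives
$$X\in[S]_{w,\alpha}\quad\text{for all sufficiently large }\alpha<\rho.\tag{2}$$

**Step 3: counting in $V$.** Each $[S]_{w,\alpha}$ has size at most $\kappa$, by (N2).

If $\operatorname{cf}\rho=\kappa^+$, then (2) shows that $\mathcal P(\kappa)$ is a union of $\kappa^+$ such sets. This contradicts $2^\kappa>\kappa^+$.

If $\operatorname{cf}\rho>\kappa^+$, then (2) puts $\kappa^+$ distinct subsets of $\kappa$ into a single $[S]_{w,\alpha}$. This is also a contradiction. ∎

## 6. Preparing the ground model

From now on we work in the collapsing case.

**Proposition 11.** *Suppose $V_0$ satisfies GCH and $\kappa$ is $(\kappa+3)$-strong in $V_0$. Then $V_0$ has a forcing extension $V$ in which:*

1. *$2^\kappa=\kappa^{++}$;*
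2. *$\nu^{+\omega}$ is a strong limit for every inaccessible $\nu<\kappa$;*
3. *there is a guide on $\kappa$;*
4. *there is an elementary $j:V\to M$ with critical point $\kappa$ and $\mathcal H(\kappa^{+3})\subseteq M$.*

Here $V_0$ denotes the initial universe, and $\mathcal H(\theta)$ is the collection of sets of hereditary size less than $\theta$. Cummings [6] gives a preparation of this kind. We give a direct proof using the lifting method of Friedman and Thompson [9] with a Silver-type forcing; compare [12]. For standard facts about Easton iterations and lifting embeddings, see [7].

For inaccessible $\delta$, let $\mathbb S(\delta)$ consist of the partial functions $p$ from $\delta^{++}\times\delta$ to $2$ such that:

- each section $\{\nu:(\xi,\nu)\in\operatorname{dom}p\}$ is nonstationary in $\delta$;
- the set $\operatorname{supp}p$ of $\xi$ with nonempty section has size at most $\delta$.

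The order is reverse inclusion. This forcing is $\delta$-closed and adds $\delta^{++}$ distinct subsets of $\delta$. If $2^\delta=\delta^+$, it has size $\delta^{++}$ and is $\delta^{++}$-cc, by the $\Delta$-system lemma.

**Lemma 12 (Fusion).** *Let $p\in\mathbb S(\kappa)$, and let $D_\nu$ $(\nu<\kappa)$ be dense open. There are $q\le p$, a club $E\subseteq\kappa$, and a continuous $\subseteq$-increasing sequence $\langle J_\nu:\nu<\kappa\rangle$ of subsets of $\kappa^{++}$ such that:*

- *$|J_\nu|\le|\nu|$ and $\operatorname{supp}q\subseteq\bigcup_\nu J_\nu$;*
- *for $\nu\in E$, every $r\le q$ whose domain includes $J_\nu\times(\nu+1)$ belongs to $D_\nu$.*

*Proof.* For $i<\kappa$ we build descending conditions $p_i$, increasing sets $J_i$, decreasing clubs $E_i$, and strictly increasing ordinals $\nu_i\in E_i$. We maintain
$$(J_i\times E_i)\cap\operatorname{dom}p_i=\emptyset.$$
Start with $p_0=p$, $J_0=\emptyset$, $E_0=\kappa$ and $\nu_0=0$. At limits take the unions of the $p_i$ and of the $J_i$, the intersection of the $E_i$, and the supremum of the $\nu_i$.

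At step $i+1$, put $R_i=J_i\times(\nu_i+1)$. There are fewer than $\kappa$ functions $\tau:R_i\to2$ compatible with $p_i$. Treat them in turn, taking unions at limits. Given the current condition $p'$, extend $p'\cup\tau$ into $D_{\nu_i}$, and then erase the values on $R_i\setminus\operatorname{dom}p_i$.

This yields $p_{i+1}\le p_i$ such that $p_{i+1}\restriction R_i=p_i\restriction R_i$ and $p_{i+1}\cup\tau\in D_{\nu_i}$ for every such $\tau$. Form $J_{i+1}$ by adding at most one element to $J_i$, with bookkeeping ensuring that every element of every $\operatorname{supp}p_k$ is eventually added. Then choose $E_{i+1}$ and $\nu_{i+1}$ as required.

Let $q=\bigcup_i p_i$. If $\xi\in J_i$ and $k\ge i$, then $(\xi,\nu_k)$ is outside $\operatorname{dom}p_k$ and lies in $R_m$ for all $m\ge k$. So the $\xi$-th section of $q$ misses the club $\{\nu_k:k\ge i\}$. Hence $q$ is a condition, and $E=\{i:\nu_i=i\}$ works. ∎

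Apply the lemma to the sets of conditions deciding the values of a name for a function. This gives the following *Sacks property* for an $\mathbb S(\kappa)$-extension of a model $W$:

> For every $f:\kappa\to W$ in the extension there is $\varphi\in W$, with $|\varphi(\nu)|\le2^{|\nu|}$ for all $\nu$, such that $f(\nu)\in\varphi(\nu)$ on a club.

Applying this to $\nu\mapsto f\restriction\nu$ shows that the range of each $f:\kappa\to\mathrm{Ord}$ is covered by a set of size $\kappa$ in $W$. In particular, $\kappa^+$ is preserved.

*Proof of Proposition 11.* Let $\mathbb I*\dot{\mathbb S}(\kappa)$ be the Easton support iteration that forces with $\mathbb S(\delta)$ at each Mahlo $\delta\le\kappa$. Let $K_0*K_1$ be generic, and put $W=V_0[K_0]$ and $V=W[K_1]$. The poset $\mathbb I$ is $\kappa$-cc and has size $\kappa$. So in $W$, $\kappa$ is inaccessible and $2^\kappa=\kappa^+$.

**Parts 1 and 2.** By the facts above, all cardinals $\ge\kappa$ are preserved, and $2^\kappa=\kappa^{++}$ in $V$. For inaccessible $\nu<\kappa$, the iteration through stage $\nu$ has a dense subset of size at most $\nu^{++}$. The remainder is closed up to the next Mahlo cardinal. So part 2 follows from GCH in $V_0$.

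**Part 3.** The models $W$ and $V$ have the same $V_\kappa$, and so the same posets $Q(\nu,\kappa)$. In $W$, list all sequences of dense open subsets of these posets as $\langle D^\xi_\nu:\nu<\kappa\rangle$, for $\xi<\kappa^+$.

Still in $W$, construct functions $H_\xi$ $(\xi<\kappa^+)$ that are descending modulo clubs and satisfy $H_\xi(\nu)\in D^\xi_\nu$. At a stage $\xi>0$, list the earlier functions in a $\kappa$-sequence, allowing repetitions. For club many $\nu$, the values at $\nu$ of the first $\nu$ functions are pairwise comparable. Their union is then a condition, which we extend into $D^\xi_\nu$. For other $\nu$, take any member of $D^\xi_\nu$.

Let $F=\{H_\xi:\xi<\kappa^+\}$. Property (G1) holds in $V$ because $\kappa^+$ is preserved.

For (G2), let $\langle D_\nu:\nu<\kappa\rangle\in V$ be given. Choose maximal antichains $f(\nu)\subseteq D_\nu$. Each has size less than $\kappa$, so it belongs to $W$. Take $\varphi\in W$ from the Sacks property. Let $D'_\nu$ be the set of conditions that extend a member of every maximal antichain in $\varphi(\nu)$. This set is dense open, since $2^{|\nu|}<\nu^*$. The sequence $\langle D'_\nu:\nu<\kappa\rangle$ lies in $W$, and $D'_\nu\subseteq D_\nu$ on a club. So some $H_\xi$ witnesses (G2).

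**Part 4.** Put $Z=(V_{\kappa+3})^{V_0}$. Take an extender embedding $j:V_0\to M_0$ with critical point $\kappa$ and $Z\subseteq M_0$. Every element of $M_0$ has the form $j(f)(z)$, where $z\in Z$ and $f$ has domain $(V_\kappa)^{V_0}$. The model $M_0$ is closed under $\kappa$-sequences in $V_0$, and by GCH it contains $\mathcal H(\kappa^{+3})^{V_0}$.

We have $j(\mathbb I)=\mathbb I*\dot{\mathbb S}(\kappa)*\dot{\mathbb T}$. Put $N=M_0[K_0*K_1]$. Using nice names, we see that $\mathcal H(\kappa^{+3})^V\subseteq N$.

The model $N$ is closed under $\kappa$-sequences in $V$. Indeed, $M_0[K_0]$ is closed under $\kappa$-sequences in $W$ by the chain condition. By the Sacks property, every $\kappa$-sequence of ordinals in $V$ is the composition of such a sequence in $W$ with a function from $\kappa$ to $\kappa$. Both of these belong to $N$.

In $N$, the tail $\mathbb T$ is closed up to the next Mahlo cardinal of $M_0$, which exceeds $|Z|^N$. The dense subsets of $j(\mathbb I)$ in $M_0$ are represented using only $\kappa^+$ functions $f$. For each fixed $f$, the dense sets among the $j(f)(z)$, $z\in Z$, induce dense open subsets of $\mathbb T$ whose intersection is dense and belongs to $N$.

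Since $\mathbb T$ is $\kappa^+$-closed in $V$, we can meet these $\kappa^+$ intersections by a filter $K_2\in V$. So $j$ lifts to
$$j:W\to M_1=N[K_2].$$
The model $M_1$ is also closed under $\kappa$-sequences in $V$.

Let $k=\bigcup K_1$, a function from $\kappa^{++}\times\kappa$ to $2$. Suppose $p\in K_1$, and $I\in W$ is a subset of $\kappa^{++}$ of size at most $\kappa$ that contains $\operatorname{supp}p$. Put
$$p_I=j(p)\ \cup\ \{((j(\xi),\nu),k(\xi,\nu)):\xi\in I,\ \nu<\kappa\}\ \cup\ \{((j(\xi),\kappa),0):\xi\in I\}.$$
Each section of $p$ misses a club, so $(j(\xi),\kappa)\notin\operatorname{dom}j(p)$. Therefore $p_I$ is a function. It belongs to $M_1$ by closure, and it is a condition in $j(\mathbb S(\kappa))$. These conditions form a directed set, which generates a filter $K_3\supseteq j[K_1]$.

We check that $K_3$ is generic over $M_1$. Let $D\in M_1$ be dense open. Write $D=j(f)(z)$, where $z\in Z$ and $f\in W$ takes dense open values. For $\nu<\kappa$, put
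$$D_\nu=\bigcap\{f(x):x\in(V_{\nu+3})^{V_0}\}.$$
These sets are dense open by $\kappa$-closure, and $j(\langle D_\nu:\nu<\kappa\rangle)(\kappa)\subseteq D$.

By density, take $q\in K_1$, $E$ and $\langle J_\nu:\nu<\kappa\rangle$ as in Lemma 12. Let $I=\bigcup_\nu J_\nu$. Then $\kappa\in j(E)$, and by continuity $j(\langle J_\nu:\nu<\kappa\rangle)(\kappa)=j[I]$. The condition $q_I$ extends $j(q)$, and its domain includes $j[I]\times(\kappa+1)$. By elementarity, $q_I\in D$.

Thus $j$ lifts, within $V$, to $j:V\to M=M_1[K_3]$. ∎

## 7. Proof of Theorem A

Work in the model $V$ of Proposition 11, with its guide $F$ and embedding $j:V\to M$. Define $w=(\kappa,F,\langle w(\alpha):\alpha<\kappa^{++}\rangle)$ recursively by
$$w(\alpha)=\{A\subseteq V_\kappa:w\restriction\alpha\in j(A)\}.$$

We check by induction that each $w\restriction\alpha$ is a point. Suppose this holds for some $\alpha<\kappa^{++}$. Then $w\restriction\alpha$ belongs to $\mathcal H(\kappa^{+3})\subseteq M$. It is also a point in $M$, since the definition is evaluated inside $\mathcal H(\kappa^{+3})$, and its rank is below $j(\kappa)$. So $w(\alpha)$ is an ultrafilter concentrating on points, and it satisfies (P1)–(P3). Property (P4) holds because $2^\kappa=\kappa^{++}$. Limit stages impose no further requirement. Hence $w$ is a point.

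Next we show that $\rho=\kappa^{++}$. Fix bijections $e_\nu:2^\nu\to\mathcal P(\nu)$ for inaccessible $\nu<\kappa$, and let $X_\alpha=j(e)_\kappa(\alpha)$ for $\alpha<\kappa^{++}$. The set
$$\{v:\ell_v<2^{\kappa_v}\text{ and }e_{\kappa_v}(\ell_v)=X_\alpha\cap\kappa_v\}$$
belongs to $w(\beta)$ exactly when $\beta=\alpha$. So its $o$-value is $\alpha$.

Let $G$ be $\mathbb P(w)$-generic. By Lemma 9 and Theorem 10, $\kappa$ is inaccessible in $V[G]$ and carries no Souslin tree.

**$\kappa$ is Mahlo.** The set $Y=\{v:\operatorname{cf}\ell_v>\kappa_v\}$ belongs to $w(\alpha)$ whenever $\operatorname{cf}\alpha=\kappa^+$. So $\{\kappa_v:v\in\Gamma\cap Y\}$ is stationary, by Lemma 9. For $v\in\Gamma\cap Y$, the cardinal $\kappa_v$ is inaccessible in $V[G_v]$ by Lemma 9, and hence in $V[G]$ by Lemma 7.

**Weakly inaccessible cardinals below $\kappa$.** Let $\delta<\kappa$ be weakly inaccessible in $V[G]$. We first show that $\delta$ is a limit point of $C$.

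Suppose not, and let $\mu<\delta\le\nu$, where $\mu$ and $\nu$ are consecutive members of $C\cup\{0\}$. By Proposition 11(2), in $V$ we have $\mu^*=\mu^{+\omega+1}$ if $\mu>0$, while $0^*=\omega_1$. Since $\delta$ is also weakly inaccessible in $V$, it follows that $\delta>\mu^*$.

By Lemma 3 and factorization, $G$ adds a generic for $\mathrm{Col}(\mu^*,{<}\nu)$. So $V[G]$ has no cardinals in the interval $(\mu^*,\nu)$. This is impossible, because $\delta\in(\mu^*,\nu]$ is a limit cardinal there.

Thus $\delta=\kappa_v$ for some $v\in\Gamma$ with $\ell_v>0$. The cardinal $\delta$ is regular in $V[G_v]$, and $2^\delta>\delta^+$ holds in $V$ by (P4). By Theorem 10, in $V[G_v]$ the cardinal $\delta$ is inaccessible and there is no $\delta$-Souslin tree. By Lemma 7, $V[G]$ and $V[G_v]$ have the same subsets of $\delta$. So both statements hold in $V[G]$. ∎

We do not claim that the large cardinal hypothesis is optimal. The proof also uses the failure of GCH in an essential way. It leaves open whether, under GCH, every inaccessible cardinal without Souslin trees is weakly compact.
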